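\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantum estimation of high-dimensional means\\
with an arbitrary matrix of integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum computer that can run a sampler forwards and backwards estimates
one expectation with error of order $1/n$ from $n$ calls, whereas ordinary
sampling gives $n^{-1/2}$. For many expectations under the same distribution,
the optimal rate has been known for worst-case families of integrands and for
some special ones. In the worst case the gain disappears once there are more
than $n$ integrands. We determine the rate for every finite family. It is
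$\Gamma(n)/n$, where $\Gamma(n)$ is the largest factorization norm of $n$
columns of the matrix of integrands. For root mean squared error, our upper and
lower bounds agree up to absolute constants. For maximum error, they determine
the number of calls up to one logarithmic factor, which cannot be removed. The
estimator uses ridge regression to project the integrands onto an ellipsoid
learned from a pilot sample, and then thresholds the coordinates. As a
consequence, every class of VC dimension $d\ge2$ can be uniformly estimated,
and agnostically learned, to accuracy $\alpha$ with
$O(d\,\alpha^{-2d/(d+1)}\log(1/\alpha))$ calls. The exponent is optimal for
uniform estimation.
\end{abstract}

\section{Introduction}\label{sec1}

We study the estimation of the mean vector
\begin{equation}\label{model}
\theta=X\mu=\sum_{j=1}^p\mu_jx_j ,
\end{equation}
where $\mu$ is an unknown probability vector and $X=(x_1,\ldots,x_p)$ is a
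known real $m\times p$ matrix. Row $i$ of $X$ lists the values of an integrand,
and $\theta_i$ is its expectation. Information about $\mu$ comes from a unitary
operator $U$ on $\mathbb{C}^p\otimes\mathbb{C}^N$ such that
\begin{equation}\label{oracle}
U|0\rangle=\sum_{j=1}^p\sqrt{\mu_j}\,|j\rangle|g_j\rangle ,
\end{equation}
with unknown unit vectors $g_j$. A classical sampling program yields such a $U$
when it is run reversibly. A \emph{query} is one application of $U$ or $U^{-1}$,
possibly controlled, and $n$ denotes the number of queries. One query followed
by a measurement gives an ordinary draw from $\mu$. When the target is a
distribution function, or the risks of all classifiers in a class, both $m$ and
$p$ are usually far larger than $n$.

For $m=1$ the optimal error has order $1/n$; see Brassard et al.\ (2002),
Montanaro (2015) and Kothari and O'Donnell (2023). For $m>1$, van Apeldoorn
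(2021) treated the identity matrix, and Heinrich (2004) and Wiegand (2004)
treated particular embeddings and smoothness classes. Cornelissen, Hamoudi and
Jerbi (2022) obtained Euclidean error
$\sqrt{\tr V}\min\{n^{-1/2},\sqrt m/n\}$ up to logarithmic factors, where $V$
is the covariance matrix of the integrands. They showed that this is optimal
in the worst case given $\tr V$. Tang (2025) reduced the logarithmic factors.
Huggins et al.\ (2022) obtained maximum error of order $\sqrt m/n$ for bounded
integrands, and van Apeldoorn et al.\ (2023) improved this to
$\max_j\|x_j\|/n$, again up to logarithmic factors.

These results leave a basic question open: what is the optimal error for a
\emph{given} $X$? The question matters most when $n<m$, since there is then no
quantum gain in the worst case. For instance, the probabilities of all
halfplanes can be estimated to within $\alpha$ from $O(\alpha^{-2})$ ordinary
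draws, and the bounds above give nothing better. To our knowledge, no
characterization valid for all $X$ and $n$ has been available. Providing one is
the purpose of this paper.

Our estimator resembles that of Shao and Deng (2012). In a linear model with
more parameters than observations, they give up the parameter itself, estimate
its projection onto the space spanned by the design by ridge regression, and
threshold the result. In (\ref{model}), too, $\mu$ cannot be recovered when $p$
is much larger than $n$. We let a pilot sample of columns play the role of the
design. The part of $\theta$ captured by a ridge projection onto this design is
estimated at the quantum rate. The remainder has so little variance that
ordinary sampling suffices for it.

In Section~\ref{sec2} we define $\Gamma(n)$ and show that no algorithm has
error of smaller order than $\Gamma(n)/n$. In Section~\ref{sec3} we show that a
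ridge regression estimator attains this bound in root mean squared error,
without any condition on $m$, $p$ or $X$. It may still be inaccurate in a few
coordinates, and in Section~\ref{sec4} we control the maximum error by
thresholding. Our results concern the number of queries; we do not bound the
number of other gates.

Several ingredients come from earlier work. Separating a low-dimensional part
of $X$ from a small remainder, and comparing with its hardest small set of
columns, appears in Zhang (2013) for sparse regression. It also appears in
Nikolov, Talwar and Zhang (2013) and Nikolov (2015) for differential privacy.
Learned control variates are well known in Monte Carlo integration [e.g.,
Oates, Girolami and Chopin (2017)]. Our quantum subroutine combines the Fourier
readout of Jordan (2005) with the catalyst method of Belovs and Yolcu (2023)
and Belovs, Jeffery and Yolcu (2024). The lower bound combines the polynomial
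method [Beals et al.\ (2001)] with an argument of Assouad's type. The
reweighting in Section~\ref{sec4} is a form of boosting [Freund and Schapire
(1997)].

Section~\ref{sec5} contains four examples, and the proofs are collected in
Section~\ref{sec6}.

\section{Identifiability and factorization norms}\label{sec2}

A prime denotes transposition, $\|\cdot\|$ is the Euclidean or Hilbert norm,
and $A\preceq B$ means that $B-A$ is nonnegative definite. The letters $c$ and
$C$ denote positive absolute constants that may change from line to line. Let
$w$ be a probability vector with positive entries, and let
$W=\operatorname{diag}(w)$. We measure errors by
\[
\|z\|_w=\Big(\sum_{i=1}^mw_iz_i^2\Big)^{1/2}
\qquad\text{or}\qquad \|z\|_\infty=\max_i|z_i| ,
\]
and write $*$ for either $w$ or $\infty$.

An algorithm has \emph{accuracy} $\alpha$ if its output satisfies
$P(\|\hat\theta-\theta\|_*\le\alpha)\ge2/3$ for every $U$ of the form
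(\ref{oracle}). It may depend on $X$ and $N$, but not on $U$. Let $e_*(n)$ be
the infimum of the $\alpha$ that are attainable with $n$ queries for every $N$.
Let $Q_*(\alpha)$ be the least $n\ge1$ with which accuracy $\alpha$ is so
attainable.

For convenience, the workspace may be any separable Hilbert space. For fixed
$N$ the set of oracles is compact, so the states visited by an algorithm lie
arbitrarily close to a finite-dimensional subspace. We may compress each
operation to that subspace and dilate it to a unitary. This changes the output
law by an arbitrarily small amount and costs no additional query.

For a nonnegative definite $m\times m$ matrix $\Sigma$, put
$\tau_w(\Sigma)=\tr(W\Sigma)$ and $\tau_\infty(\Sigma)=\max_i\Sigma_{ii}$.
Define
\begin{equation}\label{gamma}
\Gamma_*(s)=\max_{|S|\le s}\ \min\big\{\tau_*(\Sigma)^{1/2}:
x_jx_j'\preceq\Sigma\text{ for all }j\in S\big\}.
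\end{equation}
The constraint says that the columns indexed by $S$ lie in the ellipsoid with
matrix $\Sigma$. For $*=\infty$, the inner minimum is the factorization norm
$\gamma_2(X_S)$ of the submatrix with these columns. The function $\Gamma_*$ is
nondecreasing, $\Gamma_*(1)=\max_j\|x_j\|_*$, and $\Gamma_w\le\Gamma_\infty$.
Splitting $S$ into $k$ blocks and adding their matrices gives
\begin{equation}\label{sub}
\Gamma_*(ks)\le\sqrt k\,\Gamma_*(s),\qquad k=1,2,\ldots.
\end{equation}

Subtracting the same vector from all columns does not change the estimation
problem. For lower bounds we therefore use the normalization
\begin{equation}\tag{C1}\label{c1}
x_1=0 .
\end{equation}

\begin{theorem}\label{th1}
Assume (\ref{c1}). If accuracy $\alpha$ in the norm $\|\cdot\|_*$ is attainable
with $n\ge1$ queries, then $\Gamma_*(288n)\le4032\,n\alpha$. In particular,
$e_*(n)\ge c\,\Gamma_*(n)/n$.
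\end{theorem}

The reason is that $n$ queries cannot identify the presence or absence of each
of many more than $n$ items. The column of an item that remains unidentified
must lie in a multiple of the error ellipsoid of the algorithm.

\section{The ridge regression estimator of the mean vector}\label{sec3}

Assume $X\ne0$. Fix an integer $s\ge1$, a number $G\ge\Gamma_w(s)$ and a number
$0<\eta\le G^2$. Choose $T$ uniformly from $\{0,\ldots,s-1\}$ and draw a pilot
sample $j_1,\ldots,j_T$ from $\mu$. Let $\Sigma$ minimize $\tr(W\Sigma)$
subject to
\begin{equation}\label{ellipsoid}
\eta I\preceq\Sigma,\qquad x_{j_t}x_{j_t}'\preceq\Sigma,\quad t=1,\ldots,T.
\end{equation}
The only role of $\eta$ is to make $\Sigma$ invertible. Now regress every
column of $X$ on $\Sigma^{1/2}$, with coefficient and residual
\begin{equation}\label{ridge}
r_j=(\Sigma^{1/2}W\Sigma^{1/2}+h_jI)^{-1}\Sigma^{1/2}Wx_j,
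\qquad b_j=x_j-\Sigma^{1/2}r_j .
\end{equation}
The ridge parameter $h_j\ge0$ is the smallest one for which $\|r_j\|^2\le2$.
Equivalently, $r_j$ minimizes $\|x_j-\Sigma^{1/2}r\|_w$ over $\|r\|^2\le2$.
Model (\ref{model}) then becomes
\begin{equation}\label{model1}
\theta=\Sigma^{1/2}v+\sum_j\mu_jb_j,\qquad v=\sum_j\mu_jr_j .
\end{equation}

A new column need not lie in the pilot ellipsoid, or even in the span of the
pilot columns. Its residual is nevertheless small on average.

\begin{lemma}\label{le1}
We always have $\tr(W\Sigma)\le2G^2$. Moreover,
$E\sum_j\mu_j\|b_j\|_w^2\le G^2/s$, where the expectation is over $T$ and the
pilot sample.
\end{lemma}

The next lemma estimates $v$. It is the only step that needs more than ordinary
draws.

\begin{lemma}\label{le2}
Let $r_1,\ldots,r_p\in\R^m$ be known, let $v=\sum_j\mu_jr_j$, and suppose that
$\sum_j\mu_j\|r_j-v\|^2\le\rho^2$ for a known $\rho>0$. For $s>0$ and
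$0<\epsilon<1$, an algorithm with $1+2\lceil2s\rho/\epsilon^2\rceil$ queries
produces an output whose law is within total variation distance $\epsilon$ of
the normal law $N(v,s^{-2}I)$.
\end{lemma}

Let $\hat v$ be this output for the vectors in (\ref{ridge}), with $\rho^2=2$
and $\epsilon=0.01$. Draw $J_1,\ldots,J_s$ from $\mu$, independently of
everything else. The ridge regression estimator is
\begin{equation}\label{est}
\hat\theta=\Sigma^{1/2}\hat v+\frac1s\sum_{t=1}^sb_{J_t}.
\end{equation}
It uses at most $Cs$ queries in all.

\begin{theorem}\label{th2}
For every $X$, $w$ and $U$,
\[
P(\|\hat\theta-\theta\|_w\le5G/s)\ge0.87 .
\]
Consequently, under (\ref{c1}) and for every $n\ge1$,
\begin{equation}\label{result1}
c\,\frac{\Gamma_w(n)}n\le e_w(n)\le C\,\frac{\Gamma_w(n)}n .
\end{equation}
\end{theorem}

No logarithmic factor is hidden in (\ref{result1}). Applying an earlier quantum
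estimator to one factorization of the whole matrix would give a bound in terms
of $\Gamma_w(p)$. The pilot sample replaces this by $\Gamma_w(n)$, which can be
much smaller.

\section{The thresholded ridge regression estimator}\label{sec4}

Theorem~\ref{th2} does not control coordinates that have small weight. We
therefore threshold an estimate of the standard error of each coordinate, keep
those that pass, and give more weight to the others in the next run. Throughout
this section $G\ge\Gamma_\infty(s)$, so that $G\ge\Gamma_w(s)$ for every $w$.

\subsection{Coordinate selection}

Write $b_{ij}$ for the $i$th component of $b_j$. A run of (\ref{est}) selects
the set
\begin{equation}\label{select}
\M=\Big\{i:\ \Sigma_{ii}+\sum_{t=1}^sb_{iJ_t}^2\le30G^2\Big\}.
\end{equation}
No additional query is needed to find $\M$.

\begin{theorem}\label{th3}
For every $X$, $w$ and $U$:
\begin{enumerate}
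\item[(i)] $E\sum_{i\in\M}w_i\ge0.9$;
\item[(ii)] $P(i\in\M,\ |\hat\theta_i-\theta_i|>2100\,G/s)\le0.03$ for every $i$.
\end{enumerate}
\end{theorem}

Thus most of the weight is selected. Also, a coordinate is rarely both selected
and inaccurate, however small its weight may be.

\subsection{Maximum error}

Given $0<\delta<1$, make $L=\lceil5\log(2m/\delta)\rceil$ runs, each with fresh
queries. In each run take $w_i$ proportional to $2^{-k_i}$, where $k_i$ is the
number of earlier runs that selected $i$. The thresholded estimator
$\tilde\theta_i$ is a median of the values $\hat\theta_i$ from the runs that
selected $i$. It is $0$ if there is no such run.

\begin{theorem}\label{th4}
The estimator $\tilde\theta$ uses at most $Cs\log(2m/\delta)$ queries. For
every $X$ and $U$,
\[
P(\|\tilde\theta-\theta\|_\infty\le2100\,G/s)\ge1-\delta .
\]
\end{theorem}

To state the resulting characterization, let
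$s_*(\alpha)=\min\{s\ge1:\Gamma_*(s)\le\alpha s\}$.

\begin{theorem}\label{th5}
Assume (\ref{c1}). For every $\alpha>0$,
\begin{equation}\label{result2}
c\,s_w(\alpha)\le Q_w(\alpha)\le C\,s_w(\alpha),\qquad
c\,s_\infty(\alpha)\le Q_\infty(\alpha)\le C\,s_\infty(\alpha)\log(2m).
\end{equation}
The logarithm cannot be removed. For every $k\ge1$ there is a matrix with
$m=2^k$ rows for which $s_\infty(1/48)\le48^2$ and $Q_\infty(1/48)\ge k/288$.
\end{theorem}

Theorem~\ref{th5} has a combinatorial interpretation. Let
\[
D(s)=\max_{|S|\le s}\ \min_{\sigma\in\{-1,1\}^S}\|X_S\sigma\|_\infty
\]
be the largest discrepancy of at most $s$ columns. Matou\v sek, Nikolov and
Talwar (2020) proved that the hereditary discrepancy of a matrix with $m$ rows
lies between $c\gamma_2/\log(2m)$ and $C\gamma_2\sqrt{\log(2m)}$. Applied to
each $X_S$, this gives
\begin{equation}\label{disc}
c\,\Gamma_\infty(s)/\log(2m)\le D(s)\le C\,\Gamma_\infty(s)\sqrt{\log(2m)} .
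\end{equation}
Hence the optimal quantum error $e_\infty(n)$ is $D(n)/n$, up to powers of
$\log(2m)$.

\subsection{Tuning parameters}

The number $\Gamma_*(s)$ depends only on $X$, so finding it costs no query. It
can also be avoided. The estimator (\ref{est}) may use $\eta=\Gamma_w(1)^2$,
and then it does not involve $G$ at all.

For the threshold in (\ref{select}), note that the proof of
Theorem~\ref{th3}(ii) needs only $G\ge\max_{i,j}|X_{ij}|$. One may start from
this value and double $G$ until every coordinate is selected in at least $L/2$
runs. By (\ref{sub}), a value at least $\Gamma_\infty(s)$ is reached within
$2+\log_2s$ trials. The number of queries and the failure probability are
multiplied by at most the number of trials.

\section{Examples}\label{sec5}

In Examples II--IV, the rows of $X$ are the indicators of a class of subsets of
a finite domain, so that $\theta$ lists the probabilities of these sets. None
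of the upper bounds depends on the size of the domain.

\subsection{Example I: bounded integrands}

Suppose that $|X_{ij}|\le1$. The choices $\Sigma=\sum_{j\in S}x_jx_j'$ and
$\Sigma=mI$ show that $\Gamma_\infty(s)\le\min\{\sqrt s,\sqrt m\}$. Hence
\[
e_w(n)\le C\min\{n^{-1/2},\sqrt m/n\}.
\]
This is the known worst-case rate, here without logarithmic factors. The choice
$\Sigma=\max_j\|x_j\|^2I$ recovers the bound of van Apeldoorn et al.\ (2023)
for model (\ref{model}).

\subsection{Example II: VC classes and agnostic learning}

Consider the following condition, with $A\ge1$ and $d\ge2$:
\begin{equation}\tag{C2}\label{c2}
\parbox{0.82\textwidth}{For every probability vector $q$ on the domain and
$0<\epsilon\le1$, there are at most $(A/\epsilon)^d$ sets such that each member
of the class differs from one of them on a set of $q$-measure at most
$\epsilon$.}
\end{equation}
Haussler (1995) bounded this number by $e(d+1)(2e/\epsilon)^d$ when the VC
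dimension is at most $d$. Such classes therefore satisfy (\ref{c2}) with $A=16$.

\begin{lemma}\label{le3}
Under (\ref{c2}), $\Gamma_\infty(s)\le19\sqrt A\,s^{1/2-1/(2d)}$.
\end{lemma}

In agnostic learning, $\mu$ is an arbitrary distribution of labeled points. The
goal is to find a classifier whose error probability is within $\alpha$ of the
smallest in the class.

\begin{theorem}\label{th6}
Let $d\ge2$ and $0<\alpha\le1/2$.
\begin{enumerate}
\item[(i)] Every class of VC dimension at most $d$ satisfies
\[
Q_\infty(\alpha)\le C\,d\,\alpha^{-2d/(d+1)}\log(1/\alpha).
\]
The same bound holds for agnostic learning with success probability $2/3$.
\item[(ii)] For every $n$, some class of VC dimension at most $d$ has
$e_\infty(n)\ge c_d\,n^{-(d+1)/(2d)}$, where $c_d>0$ depends only on $d$.
\end{enum erate}
\end{theorem}

With ordinary draws, or with copies of the state (\ref{oracle}), agnostic
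learning requires order $d/\alpha^2$ examples [Arunachalam and de Wolf (2018)].
Salmon, Strelchuk and Gur (2024) showed that queries to $U$ and $U^{-1}$ help
when the labels are noiseless. Theorem~\ref{th6} gives a polynomial gain in
$1/\alpha$ for every VC class and arbitrary labels.

\subsection{Example III: halfspaces}

Halfspaces in $\R^d$, $d\ge2$, have VC dimension $d+1$, but they cut only
$O(s^d)$ subsets from $s$ points. By the packing lemma [Matou\v sek (1999),
Lemma 5.14], they satisfy (\ref{c2}) with $A$ depending only on $d$. The proof
of Theorem~\ref{th6}(i) then gives
\[
Q_\infty(\alpha)\le C_d\,\alpha^{-2d/(d+1)}\log(1/\alpha).
\]

Conversely, Alexander (1990) showed that some sets of $n$ points have halfspace
discrepancy at least $c_dn^{1/2-1/(2d)}$. Take such a set as the domain.
Imposing (\ref{c1}) changes $\Gamma_\infty$ by at most $1$. Since $m=O(n^d)$,
(\ref{disc}) and Theorem~\ref{th1} give
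\[
e_\infty(n)\ge c_d\,n^{-(d+1)/(2d)}(\log n)^{-1/2}
\]
for large $n$. In the plane, the number of queries is thus $\alpha^{-4/3}$ up
to logarithmic factors.

\subsection{Example IV: distribution functions}

Let the sets be $\{i,\ldots,p\}$ for $i=2,\ldots,p$. The $s\times s$ triangular
matrix of ones has $\gamma_2$ of order $\log(2s)$ [Matou\v sek, Nikolov and
Talwar (2020)]. Hence $\Gamma_\infty(s)$ has the order of
$\log(2\min\{s,p-1\})$. Suppose that $\alpha\le1/2$ and $p\ge1+\alpha^{-2}$.
Theorem~\ref{th5}, together with the reduction of rows in the proof of
Theorem~\ref{th6}(i), gives
\[
c\,\alpha^{-1}\log(1/\alpha)\le Q_\infty(\alpha)\le C\,\alpha^{-1}\log^2(1/\alpha).
\]
A whole distribution function is therefore strictly harder to estimate than one
probability, but only by logarithmic factors.

\subsection{Conclusions based on the examples}

The quantum gain is governed by the growth of $\Gamma_\infty(s)$, and the
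number of integrands enters only through a logarithm. Up to logarithmic
factors, growth $s^\gamma$ with $0\le\gamma\le1/2$ corresponds to
$\alpha^{-1/(1-\gamma)}$ queries. The examples exhibit both endpoints and a
sequence of values between them. Our lower bounds are for estimating all
coordinates. We have not shown that the exponent in Theorem~\ref{th6} is also
optimal for the easier task of finding one good classifier.

\section{Proofs}\label{sec6}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $s=288n$, fix $S$ with $1\le|S|\le s$, and let $q$ be a probability vector
on $S$. Give each $j\in S$ exactly $\lceil q_js\rceil$ slots. There are
$N\le2s$ slots in all, and we write $j(t)$ for the owner of slot $t$. For
$\xi\in\{0,1\}^N$, let $z_t=j(t)$ if $\xi_t=1$ and $z_t=1$ otherwise.

Define $U_\xi$ as follows. It first applies a fixed unitary taking $|0\rangle$
to $N^{-1/2}\sum_t|1\rangle|t\rangle$. Then, for each $t$ with $\xi_t=1$, it
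exchanges $|1\rangle|t\rangle$ and $|j(t)\rangle|t\rangle$. This oracle has the
form (\ref{oracle}), with $\mu$ the empirical distribution of
$z_1,\ldots,z_N$. By (\ref{c1}),
\[
\theta(\xi)=N^{-1}\sum_t\xi_tx_{j(t)} .
\]

Defer all measurements to the end, and let $\phi_\xi$ be the final state. The
entries of $U_\xi$ and $U_\xi^{-1}$ are affine in $\xi$. Hence $\phi_\xi$ is a
vector-valued polynomial of degree at most $n$. Let $\xi$ be uniform, let
$\xi^t$ be $\xi$ with bit $t$ flipped, and let $\hat\phi_B$ be the
Fourier--Walsh coefficients. By Parseval's identity,
\[
\sum_tE\|\phi_\xi-\phi_{\xi^t}\|^2=4\sum_B|B|\,\|\hat\phi_B\|^2\le4n .
\]
Call $t$ \emph{quiet} if its term in this sum is at most $1/36$. At most $144n$
slots are not quiet.

Let $P_\xi$ be the output law. The total variation distance between $P_\xi$ and
$P_{\xi^t}$ is at most $\|\phi_\xi-\phi_{\xi^t}\|$. Let $\nu_{\xi,t}$ be the
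measure $\min(P_\xi,P_{\xi^t})$, restricted to outputs within $\alpha$ of both
$\theta(\xi)$ and $\theta(\xi^t)$. Each restriction removes mass at most $1/3$.
Thus, for quiet $t$,
\begin{equation}\label{overlap}
E\,\nu_{\xi,t}(\R^m)\ge1-\tfrac16-\tfrac23=\tfrac16 .
\end{equation}
Put $Z=\hat\theta-\theta(\xi)$ and
$\Omega=E[ZZ'\mathbf 1\{\|Z\|_*\le\alpha\}]$, so that
$\tau_*(\Omega)\le\alpha^2$. For any $u,y\in\R^m$,
\[
(u'x_{j(t)}/N)^2\le2\{u'(y-\theta(\xi))\}^2+2\{u'(y-\theta(\xi^t))\}^2 .
\]
Integrate over $y$ with respect to $\nu_{\xi,t}$ and average over $\xi$. Since
$\xi^t$ is also uniform, (\ref{overlap}) gives
\[
x_{j(t)}x_{j(t)}'\preceq24N^2\Omega\qquad\text{for every quiet }t .
\]

Call $B\subset S$ \emph{covered} if some $\Sigma_B\succeq0$ with
$\tau_*(\Sigma_B)\le96s^2\alpha^2$ satisfies $x_jx_j'\preceq\Sigma_B$ for all
$j\in B$. We have shown that the owners of the quiet slots form a covered set.
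The other indices have total $q$-weight at most $144n/s=1/2$. So every $q$
gives weight at least $1/2$ to some covered set.

By the minimax theorem, there is a random covered set $B$ with
$P(j\in B)\ge1/2$ for every $j\in S$. The matrix $2E\Sigma_B$ then dominates
every $x_jx_j'$, $j\in S$. By convexity,
$\tau_*(2E\Sigma_B)\le192s^2\alpha^2$. Hence
$\Gamma_*(s)\le14s\alpha=4032n\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le1}]
Extend the pilot sample to independent draws $j_1,\ldots,j_s$. Let $\Sigma_t$
be the minimizer for the first $t$ draws, and let $F_t=\tr(W\Sigma_t)$. Adding
$\eta I$ to a minimizer in (\ref{gamma}) shows that
\[
\eta=F_0\le F_1\le\cdots\le F_s\le G^2+\eta .
\]
This proves the first assertion.

Fix $t<s$, and write $\Sigma=\Sigma_t$, $\Sigma_+=\Sigma_{t+1}$ and
$x=x_{j_{t+1}}$. In terms of $H=\Sigma^{-1}$, the constraints
(\ref{ellipsoid}) are $0\prec H\preceq\eta^{-1}I$ and
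$x_{j_k}'Hx_{j_k}\le1$ for $k\le t$. They define a convex set that contains
$\Sigma_+^{-1}$. The derivative of $\tr(WH^{-1})$ at its minimizer, in the
direction $\Sigma_+^{-1}-H$, is nonnegative. That is,
\[
\tr(W\Sigma\Sigma_+^{-1}\Sigma)\le\tr(W\Sigma).
\]
Consider the nonnegative definite matrix
\[
\Delta=(\Sigma_+-\Sigma)\Sigma_+^{-1}(\Sigma_+-\Sigma)
=\Sigma_+-2\Sigma+\Sigma\Sigma_+^{-1}\Sigma .
\]
It satisfies
\[
\tr(W\Delta)\le F_{t+1}-F_t
\qquad\text{and}\qquad
xx'\preceq\Sigma_+\preceq2\Sigma+\Delta .
\]

Let $z=(2\Sigma+\Delta)^{-1}x$, so that $2z'\Sigma z+z'\Delta z\le1$. Put
$r=2\Sigma^{1/2}z$ and $b=\Delta z$. Then $x=\Sigma^{1/2}r+b$ and
$\|r\|^2\le2$. By the Cauchy--Schwarz inequality,
$bb'\preceq(z'\Delta z)\Delta\preceq\Delta$. Therefore
\[
\min_{\|r\|^2\le2}\|x_{j_{t+1}}-\Sigma_t^{1/2}r\|_w^2\le F_{t+1}-F_t .
\]
The draw $j_{t+1}$ is independent of $\Sigma_t$. Taking expectations and
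averaging over $t=0,\ldots,s-1$, we obtain
\[
E\sum_j\mu_j\|b_j\|_w^2\le E(F_s-F_0)/s\le G^2/s . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{le2}]
Let $\mathcal H=\mathbb{C}^p\otimes\mathbb{C}^N$, with inner products conjugate
linear in the first argument. For $u\in\R^m$ and a unit vector
$\psi\in\mathcal H$, define
\[
H_u=\sum_j(u'r_j)\,|j\rangle\langle j|\otimes I,\qquad
a_\psi(u)=\ip{\psi}{H_u\psi},\qquad
\psi_u=(H_u-a_\psi(u))\psi .
\]
Then $\psi_u$ is orthogonal to $\psi$. For any two unit vectors $\psi$ and
$\phi$,
\begin{equation}\label{iden}
\ip{\psi}{\phi_u}-\ip{\psi_u}{\phi}=-\kappa(u)\ip{\psi}{\phi},
\qquad \kappa=a_\phi-a_\psi .
\end{equation}
Let $O_\psi=2|\psi\rangle\langle\psi|-I$. For $\psi=U|0\rangle$, this
reflection costs two queries, and $a_\psi(u)=u'v$.

Let $\nu$ be the normal law $N(0,(s^2/4)I)$, and let $\lambda^2=s\rho/4$. In
$\mathcal K=\mathcal H\otimes L^2(\nu)$, define
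\[
\chi_\psi(u)=\psi,\qquad \zeta_\psi(u)=e^{\mathrm ia_\psi(u)}\psi .
\]
In $\mathcal C=\mathcal H\otimes\{L^2(\nu\times[0,1])\oplus\ell^2\}$, define the
catalyst
\[
f_\psi(u,t)=e^{\mathrm ita_\psi(u)}
\Big(\lambda\psi+\frac{\mathrm i}{2\lambda}\psi_u\Big),
\]
with zero component in the summand $\ell^2$. The operator $O_\psi$ changes the
sign of the second term. Hence
\begin{align*}
\ip{f_\psi}{f_\phi}-\ip{O_\psi f_\psi}{O_\phi f_\phi}
&=\int\!\!\int_0^1\mathrm i\,e^{\mathrm it\kappa(u)}
\{\ip{\psi}{\phi_u}-\ip{\psi_u}{\phi}\}\,dt\,d\nu(u)\\
&=\ip{\psi}{\phi}\int(1-e^{\mathrm i\kappa(u)})\,d\nu(u)\\
&=\ip{\chi_\psi}{\chi_\phi}-\ip{\zeta_\psi}{\zeta_\phi},
\end{align*}
where the second equality uses (\ref{iden}).

Thus the families $\{\chi_\psi\oplus O_\psi f_\psi\}$ and
$\{\zeta_\psi\oplus f_\psi\}$ have the same inner products. They determine an
isometry between their closed spans. Both spans have infinite codimension,
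because of the summand $\ell^2$. So there is a unitary $V$ on
$\mathcal K\oplus\mathcal C$, not depending on $\psi$, such that
\begin{equation}\label{trans}
V(\chi_\psi\oplus O_\psi f_\psi)=\zeta_\psi\oplus f_\psi
\qquad\text{for all unit vectors }\psi .
\end{equation}

From now on, let $\psi=U|0\rangle$ and omit the subscript. Since
$\|\psi_u\|^2=\sum_j\mu_j\{u'(r_j-v)\}^2$,
\[
\|f\|^2\le\lambda^2+\frac{s^2\rho^2}{16\lambda^2}=\frac{s\rho}2 .
\]
Let $K=\lceil2s\rho/\epsilon^2\rceil$. Work in the direct sum of $K$ copies of
$\mathcal K$ and one copy of $\mathcal C$. With one query, prepare
$K^{-1/2}(\chi,\ldots,\chi;0)$. For $k=1,\ldots,K$, apply $O$ on $\mathcal C$,
and then apply $V$ on the $k$th copy of $\mathcal K$ together with
$\mathcal C$. This uses $2K$ more queries.

By (\ref{trans}), these operations take $K^{-1/2}(\chi,\ldots,\chi;f)$ to
$K^{-1/2}(\zeta,\ldots,\zeta;f)$. As they are unitary, the actual final state is
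within $2\|f\|/\sqrt K\le\epsilon$ of $K^{-1/2}(\zeta,\ldots,\zeta;0)$.

Identify $L^2(\nu)$ with $L^2(\R^m)$ by multiplying by the square root of the
density. In the last state, the $u$ register is unentangled, and its wave
function is proportional to $\exp(-\|u\|^2/s^2+\mathrm iu'v)$. The squared
modulus of its Fourier transform at $y$ is proportional to
$\exp(-s^2\|y-v\|^2/2)$. Measure the Fourier variable, and output $0$ if the
state is found in $\mathcal C$. The law of the result is within $\epsilon$ of
$N(v,s^{-2}I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose first that, given the pilot sample, $\hat v$ has exactly the law
$N(v,s^{-2}I)$. By (\ref{model1}), the two terms of (\ref{est}) then have
conditionally independent errors with mean zero. Lemma~\ref{le1} gives
\[
E\|\hat\theta-\theta\|_w^2
\le\frac{E\tr(W\Sigma)}{s^2}+\frac1sE\sum_j\mu_j\|b_j\|_w^2\le\frac{3G^2}{s^2}.
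\]
So the error exceeds $5G/s$ with probability at most $3/25$. Using the actual
law of $\hat v$ adds at most $0.01$.

Let $C_0s$ bound the number of queries. If $n\ge C_0$, take
$s=\lfloor n/C_0\rfloor$ and $G=\Gamma_w(n)$. If $n<C_0$, output $0$, which has
error at most $\Gamma_w(1)\le C_0\Gamma_w(n)/n$. This proves the upper bound in
(\ref{result1}). The lower bound is Theorem~\ref{th1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $R_i=\sum_tb_{iJ_t}^2$.

(i) By Lemma~\ref{le1}, $E\sum_iw_i(\Sigma_{ii}+R_i)\le3G^2$. Markov's
inequality gives $E\sum_{i\notin\M}w_i\le0.1$.

(ii) Condition on $T$ and the pilot sample. We may assume that
$\Sigma_{ii}\le30G^2$, since otherwise $i\notin\M$. For every $j$,
\[
|b_{ij}|\le|X_{ij}|+(2\Sigma_{ii})^{1/2}\le10G .
\]
Let $\beta_i=ER_i=s\sum_j\mu_jb_{ij}^2$. Then
$\operatorname{var}(R_i)\le100G^2\beta_i$.

If $\beta_i>40000\,G^2$, Chebyshev's inequality gives
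\[
P(i\in\M)\le P(|R_i-\beta_i|\ge\beta_i/2)\le400G^2/\beta_i\le0.01 .
\]
Otherwise, $s^{-1}\sum_tb_{iJ_t}$ has variance at most $40000\,G^2/s^2$. It
differs from its mean by more than $2000G/s$ with probability at most $0.01$.
The $i$th component of $\Sigma^{1/2}(\hat v-v)$ has a law within $0.01$ of
$N(0,\Sigma_{ii}/s^2)$. It exceeds $100G/s$ in absolute value with probability
at most $0.003+0.01$. These probabilities add up to less than $0.03$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Theorem~\ref{th3} applies to each run, conditionally on the earlier ones. The
potential $\Phi=\sum_i2^{-k_i}$ starts at $m$, and a run multiplies it by
$1-\frac12\sum_{i\in\M}w_i$. By part (i), its final value has expectation at
most $m(0.55)^L$. If some coordinate is selected fewer than $L/2$ times, then
$\Phi>2^{-L/2}$. This has probability at most $m(0.55\sqrt2)^L$.

Let $Y_i$ count the runs that select $i$ and have
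$|\hat\theta_i-\theta_i|>2100G/s$. By part (ii), $E4^{Y_i}\le(1.09)^L$. Hence
\[
P\Big(\max_iY_i\ge L/4\Big)\le m(1.09/\sqrt2)^L .
\]
The two probabilities sum to at most $2m(0.78)^L\le\delta$. Outside these
events, each median is taken over values of which a strict majority lie within
$2100G/s$ of $\theta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th5}]
If $n$ queries attain accuracy $\alpha$, then $\Gamma_*(n)\le4032n\alpha$ by
Theorem~\ref{th1}. With $k=4032^2$, (\ref{sub}) gives
$\Gamma_*(kn)\le\alpha kn$. Thus $s_*(\alpha)\le kn$.

For the upper bounds, let $s=2100^2s_*(\alpha)$. By (\ref{sub}),
$\Gamma_*(s)/s\le\alpha/2100$. Apply Theorem~\ref{th2}, or Theorem~\ref{th4}
with $\delta=1/3$, taking $G=\Gamma_*(s)$.

For the last assertion, let $p=k+1$ and $x_1=0$. On the other $k$ columns, let
the rows run through all sign vectors. Then $\Gamma_\infty(s)\le\sqrt s$, so
$s_\infty(1/48)\le48^2$.

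Suppose that an algorithm with $n$ queries has accuracy $\alpha=1/48$. Choose a
probability vector $\hat\mu$ minimizing $\|X\hat\mu-\hat\theta\|_\infty$. On
the event $\mathcal A=\{\|\hat\theta-\theta\|_\infty\le\alpha\}$, we have
\[
\sum_{j>1}|\hat\mu_j-\mu_j|=\|X(\hat\mu-\mu)\|_\infty\le2\alpha .
\]
Use the oracles $U_\xi$ from the proof of Theorem~\ref{th1}, with one slot for
each $j>1$. Flipping slot $t$ changes $\mu_{j(t)}$ by $1/k$. For quiet $t$,
(\ref{overlap}) and the triangle inequality give
\[
\frac1{6k}\le2E\big[|\hat\mu_{j(t)}-\mu_{j(t)}|\,\mathbf 1_{\mathcal A}\big].
\]
Summing over the quiet slots yields $(k-144n)/(12k)\le2\alpha$, that is,
$n\ge k/288$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le3}]
We use the dual formula of Lee, Shraibman and \v Spalek (2008):
\begin{equation}\label{dual}
\gamma_2(X_S)=\max_{w,q}\|W^{1/2}X_S\operatorname{diag}(q)^{1/2}\|_{\mathrm{tr}} .
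\end{equation}
Here $w$ and $q$ range over probability vectors on the rows and on $S$, and
$\|\cdot\|_{\mathrm{tr}}$ is the sum of the singular values. Fix $w$ and $q$.
All matrix norms below are taken after applying these weights.

Let $N_k=(A4^k)^d$. Let $K$ be the largest $k\ge1$ with $N_k\le s$, or $0$ if
there is none. Put $X^{(0)}=0$. For $k\ge1$, obtain $X^{(k)}$ from $X_S$ by
replacing each row with its approximation in (\ref{c2}) for $\epsilon=4^{-k}$.
Then $X_S-X^{(k)}$ has Frobenius norm at most $2^{-k}$ for every $k\ge0$. So
$X^{(k)}-X^{(k-1)}$ has Frobenius norm at most $3\cdot2^{-k}$, and its rank is
at most $2N_k$.

The trace norm is at most the Frobenius norm times the square root of the rank.
Hence the norm in (\ref{dual}) is at most
\[
\sum_{k=1}^K3\sqrt{2N_k}\,2^{-k}+\sqrt s\,2^{-K}\le(6\sqrt2+1)\sqrt s\,2^{-K},
\]
because successive terms of the sum have ratio $2^{d-1}\ge2$. Finally,
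$N_{K+1}>s$ implies $2^{-K}<2\sqrt A\,s^{-1/(2d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th6}]
(i) We first reduce the number of rows. The symmetric differences of members of
the class have VC dimension $O(d)$. Draw
$n_0=\lceil C(d/\alpha)\log(1/\alpha)\rceil$ points from $\mu$. By the
$\epsilon$-net theorem [Blumer et al.\ (1989)], with probability at least $0.9$
any two sets that agree on these points differ in $\mu$-measure at most
$\alpha/2$. Keep one representative of each pattern. By Sauer's lemma, their
number $m_0$ is at most $(en_0/d)^d$, so that
$\log(2m_0)\le Cd\log(1/\alpha)$.

Deleting rows does not increase $\Gamma_\infty$. By Lemma~\ref{le3}, we may
apply Theorem~\ref{th4} to the representatives with
$G=76s^{1/2-1/(2d)}$ and $\delta=0.1$. For
$s=\lceil C\alpha^{-2d/(d+1)}\rceil$, the error is at most $\alpha/2$. Estimate
the probability of each set by that of its representative. This attains
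accuracy $\alpha$ with the stated number of queries.

For learning, apply this result with accuracy $\alpha/2$ to the error sets
$\{(z,y):h(z)\ne y\}$ of the classifiers $h$. These sets have the same VC
dimension as the classifiers. Return a classifier with the smallest estimated
error.

(ii) Let $q$ be the least power of two, $q\ge2$, for which
$s=(q^{d+1}-1)/(q-1)$ is at least $n$. Then $s\le2q^d$ and $q^d\le2^dn$. Take
the hyperplanes of the $d$-dimensional projective space over the field with $q$
elements. Add one point lying in none of them, so that (\ref{c1}) holds. A
shattered set must be linearly independent and contained in a hyperplane, so
the VC dimension is at most $d$.

Let $B$ be the $s\times s$ incidence matrix. Each point lies on
$(q^d-1)/(q-1)$ hyperplanes, and each pair of points lies on
$(q^{d-1}-1)/(q-1)$. Hence $B'B\succeq q^{d-1}I$. Uniform weights in
(\ref{dual}) give $\Gamma_\infty(s)\ge q^{(d-1)/2}$. By Theorem~\ref{th1},
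\[
e_\infty(n)\ge e_\infty(s)\ge c\,q^{-(d+1)/2}\ge c_d\,n^{-(d+1)/(2d)} . \qedhere
\]
\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Alexander, R. (1990). Geometric methods in the study of irregularities of
distribution. \emph{Combinatorica} \textbf{10} 115--136.

Arunachalam, S. and de Wolf, R. (2018). Optimal quantum sample complexity of
learning algorithms. \emph{J. Mach. Learn. Res.} \textbf{19}.

Beals, R., Buhrman, H., Cleve, R., Mosca, M. and de Wolf, R. (2001). Quantum
lower bounds by polynomials. \emph{J. ACM} \textbf{48} 778--797.

Belovs, A., Jeffery, S. and Yolcu, D. (2024). Taming quantum time complexity.
\emph{Quantum} \textbf{8} 1444.

Belovs, A. and Yolcu, D. (2023). One-way ticket to Las Vegas and the quantum
adversary. arXiv:2301.02003.

Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M. K. (1989).
Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} \textbf{36}
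929--965.

Brassard, G., H{\o}yer, P., Mosca, M. and Tapp, A. (2002). Quantum amplitude
amplification and estimation. \emph{Contemp. Math.} \textbf{305} 53--74.

Cornelissen, A., Hamoudi, Y. and Jerbi, S. (2022). Near-optimal quantum
algorithms for multivariate mean estimation. In \emph{Proc. STOC}.

Freund, Y. and Schapire, R. E. (1997). A decision-theoretic generalization of
on-line learning and an application to boosting. \emph{J. Comput. System Sci.}
\textbf{55} 119--139.

Haussler, D. (1995). Sphere packing numbers for subsets of the Boolean $n$-cube
with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}
\textbf{69} 217--232.

Heinrich, S. (2004). Quantum approximation I. Embeddings of finite-dimensional
$L_p$ spaces. \emph{J. Complexity} \textbf{20}.

Huggins, W. J., Wan, K., McClean, J., O'Brien, T. E., Wiebe, N. and Babbush, R.
(2022). Nearly optimal quantum algorithm for estimating multiple expectation
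values. \emph{Phys. Rev. Lett.} \textbf{129} 240501.

Jordan, S. P. (2005). Fast quantum algorithm for numerical gradient estimation.
\emph{Phys. Rev. Lett.} \textbf{95} 050501.

Kothari, R. and O'Donnell, R. (2023). Mean estimation when you have the source
code; or, quantum Monte Carlo methods. In \emph{Proc. SODA}.

Lee, T., Shraibman, A. and \v Spalek, R. (2008). A direct product theorem for
discrepancy. In \emph{Proc. IEEE Conference on Computational Complexity}.

Matou\v sek, J. (1999). \emph{Geometric Discrepancy}. Springer, Berlin.

Matou\v sek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and
hereditary discrepancy. \emph{Int. Math. Res. Not.} \textbf{2020} 751--780.

Montanaro, A. (2015). Quantum speedup of Monte Carlo methods.
\emph{Proc. R. Soc. A} \textbf{471} 20150301.

Nikolov, A. (2015). An improved private mechanism for small databases.
arXiv:1505.00244.

Nikolov, A., Talwar, K. and Zhang, L. (2013). The geometry of differential
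privacy: The sparse and approximate cases. In \emph{Proc. STOC}.

Oates, C. J., Girolami, M. and Chopin, N. (2017). Control functionals for Monte
Carlo integration. \emph{J. R. Stat. Soc. Ser. B} \textbf{79} 695--718.

Salmon, W., Strelchuk, S. and Gur, T. (2024). Provable advantage in quantum PAC
learning. In \emph{Proc. COLT}.

Shao, J. and Deng, X. (2012). Estimation in high-dimensional linear models with
deterministic design matrices. \emph{Ann. Statist.} \textbf{40} 812--831.

Tang, L. (2025). More-efficient quantum multivariate mean value estimator from
generalized Grover gate. Preprint.

van Apeldoorn, J. (2021). Quantum probability oracles and multidimensional
amplitude estimation. In \emph{Proc. TQC}.

van Apeldoorn, J., Cornelissen, A., Gily\'en, A. and Nannicini, G. (2023).
Quantum tomography using state-preparation unitaries. In \emph{Proc. SODA}.

Wiegand, C. (2004). Quantum complexity of parametric integration.
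\emph{J. Complexity} \textbf{20}.

Zhang, L. (2013). Nearly optimal minimax estimator for high-dimensional sparse
linear regression. \emph{Ann. Statist.} \textbf{41} 2149--2175.

\endgroup
\end{document}
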